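\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lat}{Lat}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\comm}{{\approx}}

\title{Counting lattices in a fixed product of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix two regular trees of large degree, and order the torsion-free cocompact lattices in their product by covolume $v$. We show that they fall into $v^{\Theta(v)}$ commensurability classes, and that this growth comes from free quotients: for $b\le v/4$, the lattices with no free quotient of rank greater than $b$ form $v^{b+o(v)}$ classes. Simple lattices are therefore rare. Nevertheless, for suitable fixed degrees we construct exponentially many of them. The upper bound $v^{o(v)}$ extends to torsion-free cocompact lattices with dense projections in any product of two non-compact, compactly presented, totally disconnected groups.
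\end{abstract}
\maketitle

\section{Introduction}

Let $T_d$ be the $d$-regular tree. Unless stated otherwise, a \emph{lattice} is a torsion-free cocompact lattice in $\Aut(T_m)\times\Aut(T_n)$, and its \emph{covolume} is its number of vertex orbits in $T_m\times T_n$. Wise \cite{Wise} found lattices that are not residually finite, and Burger--Mozes \cite{BMb} found simple ones. Addressing a problem of Caprace \cite[Problem 4.26]{Cap}, Lazarovich--Levcovitz--Margolis \cite{LLM} showed that there are $(mn)^{\Theta(mn)}$ simple lattices of covolume $4$ as $m,n\to\infty$. They conjectured that almost every group acting simply transitively on the vertices is virtually simple.

The model for their work is the count of hyperbolic manifolds \cite{BGLM,GL}, in which the space is fixed and the volume grows. In this paper we carry out that count for products of trees: $m$ and $n$ are fixed, and the covolume tends to infinity.

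\subsection*{Counting lattices by covolume}
The \emph{corank} of a group is the largest rank of a free quotient. Let $\Lat(v)$ be the set of conjugacy classes of lattices of covolume at most $v$, and let $\Lat(v,b)$ consist of those of corank at most $b$. Write $\comm$ for abstract commensurability.

\begin{theoremA}\label{A}
Fix sufficiently large $m$ and $n$. For all sufficiently large $v$ and all integers $0\le b\le v/4$,
\[ e^{-3v}\,v^b\le|\Lat(v,b)/\comm|\le|\Lat(v,b)|\le e^{v(\log v)^{5/6}}\,v^b.\]
The last inequality holds for any fixed $m,n\ge2$ and for all $b\ge0$.
\end{theoremA}

The bound $|\Lat(v)|\le v^{O(v)}$ is immediate from counting quotient complexes. We deduce that the analogue of \cite[Conjecture 1.4]{LLM} for this ordering fails.

\begin{corollary}
For sufficiently large $m$ and $n$, we have $|\Lat(v)/\comm|=v^{\Theta(v)}$. The proportion of these classes that are virtually simple is at most $v^{-v/4+o(v)}$. The proportion represented by a lattice of corank greater than $v/5$ tends to $1$.
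\end{corollary}

\subsection*{Counting simple lattices}
The infinite families of simple lattices in \cite{BMb,Radu,LLM} are obtained by letting the degrees grow. We show that a single product of trees already carries exponentially many. Let $\Lat_{\rm s}(v)\subseteq\Lat(v)$ consist of the simple lattices, and let $H_d=U(\Alt(d))^+$ be the simple Burger--Mozes group acting on $T_d$.

\begin{theoremA}\label{B}
Fix $m\ge12$ and $n\ge20$ with $n$ divisible by $4$. For all sufficiently large $v$,
\[2^{v/5}\le|\Lat_{\rm s}(v)/\comm|\le|\Lat_{\rm s}(v)|\le e^{v(\log v)^{5/6}}.\]
The lower bound is realized by lattices in $H_m\times H_n$ with dense projections.
\end{theoremA}

The upper bound is not special to trees.

\begin{theoremA}\label{C}
Let $G_1,G_2$ be non-compact, compactly presented, totally disconnected locally compact groups, and fix a Haar measure on $G_1\times G_2$. For sufficiently large $v$, the torsion-free cocompact lattices in $G_1\times G_2$ with dense projections and covolume at most $v$ form at most $e^{v(\log v)^{5/6}}$ isomorphism classes.
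\end{theoremA}

\begin{remark}
In a simple Lie group of higher rank the number of lattices grows like $v^{\Theta(\log v)}$, by \cite{BL}, where the upper bound is conditional on the congruence subgroup problem. Theorem \ref{B} shows that irreducible lattices in a product of two simple groups can be far more numerous. Finiteness theorems for lattices in products are proved in \cite{BMc,CLB}. Some restriction on torsion is needed in Theorem \ref{A}, since Caprace--Vast \cite{CV} construct infinite ascending chains of vertex-transitive irreducible lattices with torsion.
\end{remark}

The main step in the upper bounds is Theorem \ref{partition}, which divides a quotient of $T_m\times T_n$ into cells with very few adjacent pairs. The underlying idea, that neighbouring cells of a random Voronoi tessellation in higher rank touch in many places, is due to Fr\k{a}czyk--Mellick--Wilkens \cite{FMW}, who used it to prove fixed price one. See also Khezeli \cite{Khe}, Bevilacqua--Bowen \cite{BB} and Slutsky \cite{Slu}, and see \cite{AGN} for sparse descriptions of finite quotients. Results on fixed price concern free actions, and apply to quotients that converge to their universal cover in the Benjamini--Schramm sense. A count must treat every quotient, whatever its local geometry. We do this by replacing distance with a two-parameter Green function and studying a random flat.

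We have not closed the gap between the two bounds in Theorem \ref{B}. We expect the lower one to have the correct form.

\begin{conjecture}
For all $m,n$ there is a constant $C$ with $|\Lat(v,b)|\le C^vv^b$.
\end{conjecture}

\subsection*{Outline}
In \S\ref{s:prelim} we describe lattices by square complexes and give criteria for rigidity and simplicity. The partition theorem is proved in \S\ref{s:flats}. In \S\ref{s:upper} we deduce all the upper bounds, including Theorem \ref{C}. The lower bounds in Theorems \ref{A} and \ref{B} are proved in \S\ref{s:comm} and \S\ref{s:simple}, which depend only on \S\ref{s:prelim}.

\section{Complete square complexes}\label{s:prelim}

\subsection{Local actions}
A \emph{complete complex of degree $(m,n)$} is a finite connected square complex, with edges divided into horizontal and vertical ones, in which the link of every vertex is the complete bipartite graph on $m$ horizontal and $n$ vertical half-edges. Loops and multiple edges are allowed. The map $\Gamma\mapsto\Gamma\backslash(T_m\times T_n)$ is a bijection from conjugacy classes of lattices to complete complexes, taken up to isomorphisms that preserve the two directions \cite{BMb,Wise}. The horizontal edges form an $m$-regular graph, whose components we call \emph{horizontal components}. They correspond to the $\Gamma$-orbits of vertices of $T_n$. Vertical components are defined similarly.

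The squares along a horizontal edge from $x$ to $y$ match the vertical half-edges at $x$ with those at $y$. We call this bijection \emph{transport} along the edge. Transport along closed horizontal paths at $x$ gives a permutation group of degree $n$. It is the \emph{local action} of $\Gamma$ on $T_n$, that is, the action of the corresponding vertex stabilizer on the adjacent edges. The same holds with the directions exchanged.

A \emph{four-vertex complex} is the quotient by a lattice of covolume $4$ that preserves the bipartition of each tree. Each of its two horizontal components consists of two vertices joined by $m$ edges, and likewise vertically with $n$ edges. We use the following examples.

\begin{theorem}\label{input}
\begin{enumerate}
\item {\rm(Radu \cite[Theorem 5.5]{Radu})} There is a four-vertex complex of degree $(4,5)$ whose fundamental group has no non-trivial finite quotient.
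\item {\rm(\cite[Theorem 4.2 and Lemma 4.3]{LLM})} There is $d_0\ge8$ such that, for all $m,n\ge d_0$, some four-vertex complex of degree $(m,n)$ has a simple fundamental group whose local actions contain $\Alt(m)$ and $\Alt(n)$.
\end{enumerate}
\end{theorem}

The groups in (2) are the groups $\Gamma^+$ of \cite{LLM}. Their local actions have index at most $2$ in those of $\Gamma$, which are symmetric groups.

\subsection{Rigidity}
Let $m,n\ge3$. Call a lattice \emph{rigid} if, on each of the two trees, it acts without inversions and no edge stabilizer fixes a second edge.

\begin{lemma}\label{rigid}
Isomorphic rigid lattices have isomorphic quotient complexes, where the isomorphism may exchange the two directions.
\end{lemma}
\begin{proof}
A quasi-isometry of $T_m\times T_n$ is at bounded distance from a product map, up to exchanging the factors \cite{KL,KKL}. Subgroups at finite Hausdorff distance are commensurable. Hence an isomorphism of lattices matches their two commensurability classes of vertex stabilizers. It suffices to recover each tree from its class.

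A subgroup in the class has a finite orbit on the tree, so it fixes a vertex. By rigidity, a vertex stabilizer $\Gamma_x$ fixes only $x$. Thus vertices correspond to maximal members of the class. Again by rigidity, distinct vertices $x,y$ are adjacent exactly when $\Gamma_x\cap\Gamma_y$ lies in no third maximal member.
\end{proof}

\subsection{Simplicity}
Order the edges at each vertex of $T_d$, up to even permutations. The group $H_d$ consists of the automorphisms that preserve these orderings and the bipartition \cite[\S3.2]{BMa}. Its conjugacy class does not depend on the orderings. The density argument below adapts \cite[\S3.3]{BMa} to groups that are not vertex-transitive.

\begin{proposition}\label{simple}
Let $m,n\ge8$ and let $\Gamma\le H_m\times H_n$ be a lattice whose local actions are $\Alt(m)$ and $\Alt(n)$ at all vertices. If $\Gamma$ has no non-trivial finite quotient, then it has dense projections and is simple.
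\end{proposition}
\begin{proof}
If the projections are dense, then every non-trivial normal subgroup of $\Gamma$ has finite index by \cite[Theorem 4.1]{BMb}, so $\Gamma$ is simple. We prove density in a factor $H_d$.

Given vertices $y\ne x$ of $T_d$, let $O_y$ be the set of $d-1$ neighbours of $y$ that are farther from $x$. The pointwise stabilizer in $\Gamma$ of the ball $B_r(x)$ induces a subgroup
\[D_r(x)\le\prod_{\operatorname{dist}(x,y)=r}\Alt(O_y).\]
Since $\Gamma$ is edge-transitive, it suffices to prove equality for all $x$ and all $r\ge1$. Recall that a subdirect product of non-abelian simple groups is a product of diagonal subgroups, one for each class of a partition of the factors \cite{Scott}.

Let $r=1$. The projection of $D_1(x)$ to $\Alt(O_y)$ is normal. Suppose it is trivial. Then the pointwise stabilizer of $B_1(x)$ is contained in that of $B_1(y)$, and they are equal since they have the same index in $\Gamma_x\cap\Gamma_y$. By edge-transitivity all these groups coincide, so they act trivially. The image of $\Gamma$ in $H_d$ is then infinite and virtually free, which is impossible as $\Gamma$ has no finite quotient.

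So $D_1(x)$ is subdirect. By primitivity it is either the full product or a single diagonal. In the second case the diagonal is induced by unique bijections $O_y\to O_{y'}$, because $\Aut(\Alt(d-1))=\Sym(d-1)$. Extend these by $x\mapsto x$ to the full sets of neighbours, and do the same at every vertex of $\Gamma x$. Composing along geodesics identifies the neighbour sets of all vertices of $\Gamma y$ with one set of $d$ elements. The identification is $\Gamma$-invariant, so $\Gamma$ acts transitively on this finite set, a contradiction.

Now let $r\ge2$ and let $x,x_1,\dots,x_r=y$ be a geodesic. Take $\sigma\in\Alt(O_y)$ and $y'\in O_{x_{r-1}}\setminus\{y\}$. By induction, some $g\in\Gamma$ acts on $B_r(x)$ as a $3$-cycle in $O_{x_{r-1}}$ that moves $y$ and fixes $y'$. Likewise some $h\in\Gamma$ acts on $B_r(x_1)$ as $\sigma$. The commutator $hg^{-1}h^{-1}g$ fixes $B_r(x)$, since $h$ is trivial on the part of this ball on the $x_1$-side of the edge $xx_1$, and $g$ is trivial on the other part. It acts as $\sigma$ on $O_y$ and trivially on $O_{y'}$. Hence $D_r(x)$ is subdirect, and distinct points of $O_{x_{r-1}}$ lie in distinct classes. If the class of $y$ contained a vertex outside $O_{x_{r-1}}$, then $g$ would preserve this class, and it would contain $gy$. So all classes are singletons.
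\end{proof}

\section{Random flats}\label{s:flats}

In this section and the next, $m,n\ge2$, and $C$ denotes a constant that depends only on $m$ and $n$ and may change from line to line. Our aim here is the following.

\begin{theorem}\label{partition}
Let $L\ge C$ be an integer. Let $X$ be a complete complex with vertex set $V$, all of whose horizontal and vertical components have at least $L$ vertices. Then $V$ has a partition into cells of size at most $e^{CL\log L}$ such that at most $C|V|L^{-1/4}(\log L)^6$ pairs of distinct cells are joined by an edge.
\end{theorem}

Let $P$ and $Q$ be the transition matrices of simple random walk on the horizontal and vertical graphs of $X$. They are symmetric, and they commute because their lifts to $T_m\times T_n$ do. Put $\rho=1-1/L$ and $M=\lceil2L\log L\rceil$, and define
\[K=L^{-2}\sum_{s,t\ge0}\rho^{s+t}P^sQ^t,\qquad \ell(x,z)=\lfloor-\log K(x,z)\rfloor.\]
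The matrix $K$ is positive, symmetric and stochastic. We call $\ell(x,z)$ the \emph{level} of $x$ with respect to $z$. Discarding terms of the series gives
\begin{equation}\label{harnack}
K(x,z)\ge\rho^{s+t}\,P^sQ^t(x,y)\,K(y,z)\qquad(x,y,z\in V).
\end{equation}

Choose a vertex of $X$ uniformly at random and lift it to $(\alpha_0,\beta_0)\in T_m\times T_n$. Run four independent simple random walks: $(\alpha_s)_{s\ge0}$ and $(\alpha_{-s})_{s\ge0}$ in $T_m$, and $(\beta_t)_{t\ge0}$ and $(\beta_{-t})_{t\ge0}$ in $T_n$. For a \emph{position} $p=(s,t)\in\bbZ^2$, let $x_p\in V$ be the image of $(\alpha_s,\beta_t)$. We call $(x_p)$ the \emph{random flat}. Its law does not depend on the chosen lift.

\begin{lemma}\label{stationary}
The law of the random flat is invariant under translations of $\bbZ^2$ and under reflection in either coordinate.
\end{lemma}
\begin{proof}
Invariance under reflections is clear. The step from $x_{0,0}$ to $x_{1,0}$ follows a uniformly random oriented horizontal edge. Given this edge, the flat is produced from a lift of it, independent walks in $T_m$ from its two ends, and the two-sided walk $\beta$. The same description applies to the step from $x_{-1,0}$ to $x_{0,0}$. This gives invariance under horizontal translation, and the vertical case is identical.
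\end{proof}

We need two properties of the random flat on the square $\Omega=\{0,\dots,M\}^2$. The first says that rows and columns do not linger at a vertex.

\begin{lemma}\label{visits}
With probability at least $1-CM^{-3}$, no vertex occurs more than $C\sqrt\tau\log L$ times among any $\tau$ consecutive positions in a row or column of $\Omega$, for any $\tau$.
\end{lemma}
\begin{proof}
We treat rows, which are simple random walks on the horizontal graph. Fix $x\in V$ and $\tau\le M+1\le L^2$. Put $g(y)=\sum_{s<\tau}P^s(x,y)$ and $h=g(x)$. Then $\sum_yg(y)=\tau$, and summing over horizontal edges,
\[\frac1m\sum_{yy'}(g(y)-g(y'))^2=\langle g,(I-P)g\rangle=\langle g,\delta_x-P^\tau\delta_x\rangle\le h.\]
The set $\{g\ge h/2\}$ has at most $2\tau/h$ elements. If it contains the horizontal component of $x$, then $h\le2\tau/L\le2\sqrt\tau$. Otherwise a horizontal path of length at most $2\tau/h$ leads from $x$ out of this set, and Cauchy--Schwarz gives $h\ge h^3/(8m\tau)$. In both cases $h\le h_0:=\sqrt{8m\tau}$.

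By Markov's inequality and the strong Markov property, the first vertex of a segment of $\tau$ positions occurs more than $k\lceil2h_0\rceil$ times in it with probability at most $2^{-k}$. Take $k=\lceil6\log_2M\rceil$ and a union bound over the $O(M^3)$ segments. For any other vertex, apply the result to the subsegment starting at its first occurrence.
\end{proof}

The second says that the flat returns to a vertex only across regions where the level is nearly constant.

\begin{lemma}\label{returns}
With probability at least $1-CM^{-3}$, the following holds. If $p,q\in\Omega$ satisfy $x_p=x_q$, and $w$ lies in the rectangle with opposite corners $p$ and $q$, then
\[|\ell(x_w,z)-\ell(x_p,z)|\le C\log L\qquad\text{for all }z\in V.\]
\end{lemma}
\begin{proof}
Fix $p,q,w$. By Lemma \ref{stationary} we may assume that $p=0$ and that $q$ has non-negative coordinates. Write $q-w=(s,t)$. Given the walks $\alpha$ and $\beta$ from time $0$ up to the coordinates of $w$, the vertex $x_q$ has law $P^sQ^t(x_w,\cdot)$. So the event
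\[x_q=x_p\quad\text{and}\quad P^sQ^t(x_w,x_p)<M^{-9}\]
has probability at most $M^{-9}$. There are at most $(M+1)^6$ triples. If none of these events occurs, then $x_p=x_q$ implies $\rho^{s+t}P^sQ^t(x_w,x_p)\ge\rho^{2M}M^{-9}\ge L^{-C}$. As $P^sQ^t$ is symmetric, we may apply \eqref{harnack} in both directions.
\end{proof}

We now show that the common starting point of two walks is hard to guess from their endpoints, even if its level is known.

\begin{proposition}\label{guess}
Let $x\in V$ be uniform, and given $x$ let $z,z'$ be independent with law $K(x,\cdot)$. For every function $F\colon V\times V\times\bbZ\to V$, the probability that $F(z,z',\ell(x,z))=x$ is at most $CL^{-1/4}(\log L)^4$.
\end{proposition}
\begin{proof}
For $a,b\ge0$, call a position $p\in\{0,\dots,a\}\times\{0,\dots,b\}$ \emph{marked} if
\[x_p=F\big(x_{0,0},\,x_{a,b},\,\ell(x_p,x_{0,0})\big),\]
and let $N_{a,b}$ be the number of marked positions. We can realize $(x,z,z')$ as $(x_{0,0},x_{-s,-t},x_{s',t'})$, where $(s,t,s',t')$ is chosen independently of the flat with probability $L^{-4}\rho^{s+t+s'+t'}$. Translating by $(s,t)$ shows that the probability in question equals
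\begin{equation}\label{sum}
\sum_{a,b\ge0}L^{-4}\rho^{a+b}\,\mathbb E(N_{a,b}).
\end{equation}
The terms with $a>M$ or $b>M$ add up to at most the probability that one of $s,t,s',t'$ exceeds $M/2$, which is at most $4/L$.

Fix $a,b\le M$ and assume the conclusions of Lemmas \ref{visits} and \ref{returns}. By the level of a position $p$ we mean $\ell(x_p,x_{0,0})$. Since $K(x_p,x_{0,0})\ge L^{-2}(\rho/(m+n))^{2M}$, at most $CM$ levels occur. Let $S_j$ be the set of marked positions of level $j$. All of them carry the same vertex. Suppose $S_j$ is non-empty, and the smallest rectangle containing it has $k$ columns and $l$ rows. Lemma \ref{visits} gives
\[|S_j|\le C\min(l\sqrt k,k\sqrt l)\log L\le C(kl)^{3/4}\log L.\]

Some two points of $S_j$ span a rectangle with at least $kl/6$ positions. Indeed, take a leftmost and a rightmost point. If their heights differ by at least $(l-1)/3$, they will do. Otherwise a highest or a lowest point differs in height by at least $(l-1)/3$ from both, and is at horizontal distance at least $(k-1)/2$ from one of them.

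Let $A_j$ be the number of positions in $\Omega$ whose level is within $C\log L$ of $j$. By Lemma \ref{returns}, $kl\le6A_j$. Also $\sum_jA_j\le CM^2\log L$. H\"older's inequality now gives
\[N_{a,b}\le C\log L\sum_{S_j\ne\emptyset}A_j^{3/4}\le C(\log L)\,M^{1/4}(M^2\log L)^{3/4}\le CL^{7/4}(\log L)^4.\]
The event that one of the two lemmas fails contributes at most $C$ to $\mathbb E(N_{a,b})$. Since $\sum_{a,b}L^{-4}\rho^{a+b}=L^{-2}$, the result follows from \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
We use a standard coupling of the measures $K(x,\cdot)$; compare \cite{KT}. Let $(u_z)_{z\in V}$ be independent exponential variables of mean $1$. Let $c(x)$ be the vertex $z$ that minimizes $u_z/K(x,z)$. Then $c(x)$ has law $K(x,\cdot)$, and the minimum is exponential of mean $1$. Call $x$ \emph{good} if the minimum is at most $\log L$ and $c(x)$ is within distance $2M$ of $x$. Each vertex is good with probability at least $1-3/L$.

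Group the good vertices into cells according to the value of $c$, and put every other vertex in a cell of its own. Each cell lies in a ball of radius $2M$, so it has the required size. The expected number of adjacent pairs of cells involving a vertex that is not good is at most $C|V|/L$.

Let $F(z,z',j)$ be a vertex $x$ that maximizes $K(x,z')$ subject to $\ell(x,z)=j$, or any vertex if this level does not occur. Suppose $x,y$ are adjacent good vertices with $c(x)=z\ne z'=c(y)$, and put $x^*=F(z,z',\ell(x,z))$. Then $K(x,z)\le eK(x^*,z)$, and \eqref{harnack} gives $K(y,z')\le CK(x,z')\le CK(x^*,z')$. Therefore
\[u_z\le CK(x^*,z)\log L\qquad\text{and}\qquad u_{z'}\le CK(x^*,z')\log L.\]
For fixed $x^*$ and $z\ne z'$, these inequalities hold with probability at most the product of their right-hand sides. So the expected number of such pairs $(z,z')$ is at most
\[C(\log L)^2\sum_{x^*=F(z,z',\ell(x^*,z))}K(x^*,z)K(x^*,z'),\]
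where the sum is over triples $(x^*,z,z')$. This sum is $|V|$ times the probability in Proposition \ref{guess}. Hence some choice of $(u_z)$ gives the required partition.
\end{proof}

\section{Upper bounds on lattice counts}\label{s:upper}

Let $v$ be large and put $L=\lceil(\log v)^{4/5}\rceil$. We count complete complexes with at most $v$ vertices according to whether they have a component with fewer than $L$ vertices.

\begin{proposition}\label{large}
At most $\exp\big(Cv(\log v)^{4/5}(\log\log v)^6\big)$ complete complexes with at most $v$ vertices have all their horizontal and vertical components of size at least $L$.
\end{proposition}
\begin{proof}
Take the partition of Theorem \ref{partition}, with cells of size at most $k=e^{CL\log L}$ and at most $E=CvL^{-1/4}(\log L)^6$ adjacent pairs. Number the vertices so that cells are intervals, and number the half-edges at each vertex. There are at most $2^v$ choices for the intervals and $v^{3E}$ for the list of adjacent pairs. Each cell is adjacent to at most $Ck$ others, so each half-edge now has at most $Ck^2$ possible partners. This determines the $1$-skeleton. Finally, the square at each of the at most $mnv$ corners has at most $C$ possible boundaries. The logarithm of the total is at most $CE\log v+CvL\log L$.
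\end{proof}

\begin{proposition}\label{small}
At most $C^vv^b$ complete complexes with at most $v$ vertices, and with fundamental group of corank at most $b$, have a horizontal or vertical component of size less than $L$.
\end{proposition}
\begin{proof}
By symmetry, suppose that $X$ has a vertical component $Y_0$ with $|Y_0|<L$ vertices. For each vertical component $Y$, let $\widehat Y\to Y$ be the $m$-fold cover whose vertices are the horizontal half-edges at $Y$ and whose edges are given by transport. Passing to the opposite half-edge defines an involution $\iota$ of the graph $\bigsqcup\widehat Y$. These covers and $\iota$ determine $X$.

Let $\Theta$ be the graph with a vertex for each $Y$, and an edge for each pair of distinct components of $\bigsqcup\widehat Y$ exchanged by $\iota$. It is connected, its degrees are at most $m$, and $\pi_1X$ surjects onto $\pi_1\Theta$. So at most $b$ edges lie outside a spanning tree. We make the following choices.
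\begin{enumerate}
\item Choose $\Theta$, a spanning tree rooted at $Y_0$, and the numbers $|Y|$. There are at most $C^v$ choices for the tree, these numbers, and the number of remaining edges that start at each vertex. There are at most $v^b$ choices for the other ends of those edges.
\item Choose the graph $Y_0$, in at most $(nL)^{nL}\le C^v$ ways.
\item Once $Y$ is known, choose $\widehat Y\to Y$ and assign components of $\widehat Y$ to the half-edges of $\Theta$ at $Y$. This can be done in at most $C^{|Y|}$ ways.
\item Each child $Y'$ of $Y$ in the tree is covered by a known component $Z$ of $\widehat Y$. Number the half-edges at each vertex of $Y'$ and lift the numbering to $Z$. Given this lift and one fibre, all other fibres are found by following half-edges with equal numbers. So there are at most $(2\cdot n!)^{|Z|}\le C^{|Y|}$ possibilities for $Y'$. Repeat (3) and (4) down the tree.
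\item On each component $Z$, the map $\iota$ is now an isomorphism onto a known graph. It is determined by the image of one vertex and the bijections of half-edges, which gives at most $C^{|Z|}$ choices.
\end{enumerate}
Since $\sum|Y|\le v$, the product of these bounds is at most $C^vv^b$.
\end{proof}

As $4/5<5/6$, the two propositions give the upper bound in Theorem \ref{A}. A simple group has corank $0$, so the upper bound in Theorem \ref{B} follows as well.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\mathcal G_i$ be a Cayley--Abels graph of $G_i$, with vertex set $G_i/U_i$ for a compact open subgroup $U_i$. These graphs are regular, of degrees $m,n\ge2$. By compact presentability, their fundamental groups are normally generated by closed paths of length at most some $R$ \cite[Chapter 8]{CH}.

A lattice $\Gamma$ as in the statement acts freely on the square complex $\mathcal G_1\times\mathcal G_2$. The quotient $X$ is a complete complex, and its number of vertices is a fixed multiple of the covolume. By density, $\Gamma$ is transitive on each $G_i/U_i$, so the horizontal and vertical graphs of $X$ are connected. Apart from the at most $e^{O(v)}$ complexes with fewer than $L$ vertices, Proposition \ref{large} therefore bounds the number of possibilities for $X$. Finally, $\Gamma$ is the quotient of $\pi_1X$ by the closed paths of length at most $R$ that lift to closed paths in $\mathcal G_1\times\mathcal G_2$. There are $e^{O(v)}$ choices for this set of paths.
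\end{proof}

\section{Counting commensurability classes}\label{s:comm}

We glue simple lattices along a cubic graph, in the spirit of the graphs of manifolds used in \cite{GL}. Let $d=d_0$ be as in Theorem \ref{input}, and assume $m\ge d$ and $n\ge3d+6$.

Let $s\ge2$. Take a cycle with vertex set $\bbZ/2s$, and add the \emph{chords} of a perfect matching that contains the pair $\{0,1\}$. Call the resulting cubic graph $\Theta$. Give the edges of the cycle weights $d$ and $d+1$ alternately, starting with $d$ on $\{0,1\}$, and give the chords weight $n-2d-1$. Then change the weights of the cycle edge and the chord joining $0$ to $1$ to $d+2$ and $n-2d-3$ respectively. The five weights used are distinct, and the weights at each vertex add up to $n$.

Place at each vertex of $\Theta$ a graph with two vertices joined by $m$ edges. For each edge of weight $k$, take a complex of degree $(m,k)$ from Theorem \ref{input}(2). Identify its two horizontal components with the graphs at the ends of the edge, respecting the bipartition of $T_m$. The result is a complete complex $X_\Theta$ of degree $(m,n)$ with $4s$ vertices.

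Each piece has an infinite simple fundamental group, which dies in every finite or free quotient of $\pi_1X_\Theta$. These quotients therefore factor through $\pi_1\Theta$. In particular the corank is $s+1$, and every finite cover of $X_\Theta$ is pulled back from a cover of $\Theta$.

\begin{lemma}\label{few}
For fixed $s$, at most $16^s$ matchings give lattices in any one commensurability class.
\end{lemma}
\begin{proof}
Consider a finite cover of $X_\Theta$. It is assembled from the same pieces. Its local actions on $T_m$ contain $\Alt(m)$. Each local action on $T_n$ has three orbits, whose sizes are the weights, and induces at least the alternating group on each. As the sizes are distinct, it contains the product of the three alternating groups. So all finite-index subgroups of $\pi_1X_\Theta$ are rigid. They have two vertex orbits on $T_m$ and more than two on $T_n$.

By Lemma \ref{rigid}, if $\Theta$ and $\Theta'$ give commensurable lattices, then $X_\Theta$ and $X_{\Theta'}$ have finite covers that are isomorphic, with directions preserved. Hence $\Theta$ and $\Theta'$ have a common cover as weighted graphs.

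Let $\delta(y)$ be the distance from a vertex $y$ to an edge of weight $d+2$, measured without using chords. This function is preserved by weighted covers. So the set of pairs $\{\delta(y),\delta(y')\}$, taken over all chords $yy'$, is the same for $\Theta$ and $\Theta'$. Each value of $\delta$ is taken at exactly two vertices of the cycle. Thus, given $\Theta$, each vertex has at most four possible partners in $\Theta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Only the lower bound remains. For $b\le2$ it suffices that $\Lat(v,0)$ is non-empty, which holds by Theorem \ref{input}(2). For $3\le b\le v/4$ take $s=b-1$. There are $(2s-3)!!\ge(b-2)!$ matchings. By Lemma \ref{few} and the inequality $v^b/b!\le e^v$, the number of commensurability classes is at least
\[(b-2)!\,16^{-b}\ge b!\,64^{-b}\ge v^be^{-v}64^{-v/4}\ge e^{-3v}v^b.\qedhere\]
\end{proof}

\section{Counting simple lattices}\label{s:simple}

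We now prove the lower bound in Theorem \ref{B}. We join two long cycles by copies of the identity map and of two reflections, and then alter some of the squares. As in \cite{BMb,Radu,LLM}, we insert a known complex in order to exclude finite quotients.

\subsection{The complexes}
Put $N=n/2$, an even number that is at least $10$. Let $r\ge14$ be an integer not divisible by $3$. We call $1,\dots,m$ \emph{letters} and $1,\dots,N$ \emph{labels}. Letters $i\le m-4$ are \emph{straight}. Define involutions of $\bbZ/2r$ by
\[\varphi_i(x)=\begin{cases}x& i\le m-4,\\ -x& i=m-3,\ m-2,\\ 6-x& i=m-1,\ m.\end{cases}\]
The two reflections fix $0,r$ and $3,r+3$ respectively. The group they generate contains all even translations. So it is transitive on the even elements, on the odd elements, and on the \emph{intervals} $\{x,x+1\}$.

Take vertices $p_x,q_x$ for $x\in\bbZ/2r$. For each label, join $p_x$ to $p_{x+1}$ and $q_x$ to $q_{x+1}$ by vertical edges with that label. We call these $p$-edges and $q$-edges. For each letter $i$, join $p_x$ to $q_{\varphi_i(x)}$ by a horizontal edge $e(x,i)$. For each $x$, letter $i$ and label $k$, attach a square $S(x,i,k)$ along $e(x,i)$, $e(x+1,i)$ and the two vertical edges labelled $k$ that join their ends. This is a complete complex of degree $(m,n)$.

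Choose generators $\sigma_1,\sigma_2$ of $\Alt(m-4)$. Let $\pi_1=(1\,2\,3)$ and $\pi_2=(2\,3\,\cdots\,N)$. These generate $\Alt(N)$, and each has a fixed point. Given $\Sigma\subseteq\{11,\dots,r-2\}$, make the following changes.
\begin{enumerate}
\item[(M1)] Replace the twenty squares $S(5,i,k)$ with $i\le4$ and $k\le5$ by the squares of Radu's complex from Theorem \ref{input}(1), on the same edges. Make the same replacement three more times, with $4$ added to the letters, with $5$ added to the labels, and with both.
\item[(M2)] For $i=1,2$ and all $k$, replace the $q$-edge of $S(7,i,k)$ by the parallel edge labelled $\pi_i(k)$.
\item[(M3)] For $x\in\{9\}\cup\Sigma$, straight $i$ and $k=1,2$, replace the side $e(x+1,i)$ of $S(x,i,k)$ by $e(x+1,\sigma_k(i))$.
\item[(M4)] For $x=0,r$, in all squares with label $1$ or $2$, exchange the side $e(x,1)$ with $e(x,m-3)$, and $e(x,2)$ with $e(x,m-2)$. For $x=3,r+3$ do the same, with $m-1,m$ in place of $m-3,m-2$.
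\end{enumerate}
These changes affect disjoint sets of squares, and after each one every corner still lies in exactly one square. We obtain a complete complex $X_\Sigma$ with $4r$ vertices. Let $\Gamma_\Sigma$ be its fundamental group.

\subsection{Local actions and finite quotients}

\begin{lemma}\label{local}
Up to conjugacy $\Gamma_\Sigma\le H_m\times H_n$, and its local actions are $\Alt(m)$ and $\Alt(n)$ at all vertices.
\end{lemma}
\begin{proof}
Horizontal edges exchange $p$ with $q$ and preserve the parity of $x$, while vertical edges do the opposite. So $\Gamma_\Sigma$ preserves both bipartitions. Name the horizontal half-edges at each vertex by their letters, and the vertical ones by pairs $(\pm,k)$, where the sign is the direction along the cycle. Before the changes, every transport is the identity or a product of $N$ transpositions. The changes (M2)--(M4) compose transports with even permutations. So does (M1), since each permutation from Radu's complex occurs twice. Thus all transports are even, which proves the first assertion.

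We use the fact that $\Alt(S)$ and $\Alt(S')$ generate $\Alt(S\cup S')$ when $S,S'$ intersect and have at least three elements each.

The vertical components are the $p$-cycle and the $q$-cycle, and the same argument applies to both. By (M3), closed paths over $\{9,10\}$ give the alternating group on the straight letters. By (M4), closed paths over $\{0,1\}$ and $\{3,4\}$ give $(1,\,m-3)(2,\,m-2)$ and $(1,\,m-1)(2,\,m)$. Transport along edges labelled $3$ fixes the last four letters. Moving these permutations to one vertex along such edges, we generate $\Alt(m)$.

There are two horizontal components, one for each parity. They remain connected without the edges involved in (M4), each of which is parallel to an edge $e(x,3)$. Transport along any other horizontal edge preserves the division of the vertical half-edges into two halves by sign. By (M2), the local actions at $p_7$ and $p_8$ contain the alternating group on one half. The same is therefore true at $p_3$ and $p_0$. At each of these two vertices, (M4) gives a closed path of length two that exchanges $(+,k)$ with $(-,k)$ exactly for $k\le2$, and another that does so exactly for $k>2$. Conjugating, we obtain the alternating groups on the other half and on a set that meets both halves. These generate $\Alt(n)$.
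\end{proof}

\begin{lemma}\label{noquotient}
The group $\Gamma_\Sigma$ has no non-trivial finite quotient.
\end{lemma}
\begin{proof}
Fix a homomorphism from $\Gamma_\Sigma$ to a finite group. Call two edges with the same ends \emph{equivalent} if the loop they form has trivial image. If three sides of a square are equivalent to the corresponding sides of another square, then so is the fourth. Call an interval $\{x,x+1\}$ \emph{collapsed} if all $p$-edges over it are equivalent, and so are all $q$-edges.

\medskip
\textbf{Claim 1: the interval $\{7,8\}$ is collapsed.}
The fundamental group of Radu's complex has trivial image, so $e(6,1),e(6,2),e(6,3)$ are equivalent. The squares $S(6,i,1)$ show that $e(7,1),e(7,2),e(7,3)$ are equivalent. Now compare $S(7,i,k)$ with $S(7,3,k)$ for $i=1,2$. Taking $k$ fixed by $\pi_i$ shows that $e(8,i)$ is equivalent to $e(8,3)$. For arbitrary $k$, it follows that the $q$-edges labelled $k$ and $\pi_i(k)$ are equivalent. So all $q$-edges over $\{7,8\}$ are equivalent, and the squares $S(7,3,k)$ give the same for the $p$-edges.

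\medskip
\textbf{Claim 2: every interval is collapsed, and edges exchanged in (M4) are equivalent.}
Suppose $J=\{x,x+1\}$ is collapsed. If $J$ contains a point $y\in\{0,r,3,r+3\}$, then comparing $S(x,i,1)$ with $S(x,i,3)$ for $i=1,2$ shows that the edges exchanged at $y$ are equivalent.

Let $j$ be a letter that is not straight. The squares with letter $j$ whose $p$-edges lie over $J$ or $\varphi_j(J)$ were changed only if $J$ contains a fixed point of $\varphi_j$. In that case, sides were replaced by equivalent ones. Comparing these squares for different labels shows that $\varphi_j(J)$ is collapsed. The claim follows from Claim 1 and transitivity on intervals.

\medskip
\textbf{Claim 3: for each $x$, the edges $e(x,i)$ with $i$ straight are equivalent.}
For $x=10$, compare $S(9,i,k)$ with $S(9,i,3)$ for $k=1,2$, and use the transitivity of $\langle\sigma_1,\sigma_2\rangle$. Transport along the $p$-edge labelled $3$ matches the straight edges at $x$ with those at $x+1$. By Claim 2, the statement therefore passes from $x$ to $x+1$.

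\medskip
Take the spanning tree formed by the edges $e(x,3)$ and the path labelled $3$ through $p_0,p_1,\dots,p_{2r-1}$. Each oriented edge then has a value in the finite group. By the claims, the straight edges and the edges involved in (M4) have trivial value. So do all vertical edges, except that those over $\{-1,0\}$ share some value $t$. Consider the strip of squares $S(x,m-3,3)$ for $0\le x<r$. Its ends have trivial value, one of its sides runs from $p_0$ up to $p_r$, and the other runs from $q_0$ down to $q_{-r}=q_r$. Hence $t=1$. Finally, the squares $S(x,j,3)$ show that the remaining horizontal edges have trivial value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemmas \ref{local} and \ref{noquotient} and Proposition \ref{simple}, each $\Gamma_\Sigma$ is a simple lattice in $H_m\times H_n$ with dense projections. It is rigid by Lemma \ref{local}. Commensurable infinite simple groups are isomorphic. So by Lemma \ref{rigid}, if $\Gamma_{\Sigma'}$ is commensurable with $\Gamma_\Sigma$, there is an isomorphism $X_{\Sigma'}\to X_\Sigma$. It preserves the directions, because every vertex has two vertical neighbours whereas $p_1$ has three horizontal ones. There are thus at most $8r$ possibilities for its restriction to the vertices $p_x$.

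For $11\le x\le r-2$, we have $x\notin\Sigma'$ exactly when all edges from $p_x$ to $p_{x+1}$ in $X_{\Sigma'}$ have the same transport. Hence $\Sigma'$ is determined by $\Sigma$ and this restriction. We obtain at least $2^{r-12}/(8r)$ commensurability classes of covolume $4r$. Given large $v$, choose $r$ not divisible by $3$ with $v-8<4r\le v$. The number of classes is then at least $2^{v/5}$.
\end{proof}

\end{document}
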